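\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\Homeo}{\textnormal{Homeo}}
\newcommand{\Diff}{\textnormal{Diff}}
\newcommand{\SL}{\textnormal{SL}}
\newcommand{\PSL}{\textnormal{PSL}}
\newcommand{\Var}{\textnormal{Var}}
\newcommand{\bpr}{\noindent \textbf{Proof}: ~}
\newcommand{\epr}{~$\blacksquare$\medskip}

\begin{document}
\title{Kazhdan's Property (T) in groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there exist infinite groups with Kazhdan's Property (T) acting faithfully on the circle. For every $\alpha<1/2$, there is one acting by diffeomorphisms of class $C^{1+\alpha}$. The exponent in Navas' finiteness theorem is therefore optimal.

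More generally, every countable group of orientation-preserving homeomorphisms of the circle is contained in a simple one with Property (T). As an application, every countable left-orderable group embeds in a left-orderable group with Property (T).
\end{abstract}
\maketitle

\section{Introduction}

Throughout, Hilbert spaces are real, and Property (T) and the Haagerup Property refer to the discrete topology. We write $\Homeo_+(S^1)$ for the group of orientation-preserving homeomorphisms of the circle, and $\Diff^\infty_+(S^1)$ for the subgroup of smooth diffeomorphisms. For $0<\alpha<1$, the subgroup $\Diff^{1+\alpha}_+(S^1)$ consists of the $C^1$ diffeomorphisms with $\alpha$-H\"older derivative. A countable group has Property (T), or is a {\em Kazhdan group}, if each of its isometric actions on a Hilbert space fixes a point; see \ref{reminder}.

Given a group of transformations, one would like to know how rigid its countable subgroups can be. Cornulier \cite[Theorem 1.14]{Co1} determined the connected Lie groups in which every countable subgroup has the Haagerup Property, so that every Kazhdan subgroup is finite. By the work of Guentner, Higson and Weinberger \cite{GHW}, the group $\PSL_2(\R)$ of projective transformations of the circle is one of them. It is a well-known problem whether the Kazhdan subgroups of the whole group $\Homeo_+(S^1)$ are finite as well; see \cite[Chap. 7]{BHV} and \cite{Na2}. We show that they are as abundant as possible.

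\begin{thm}\label{main}
Let $\Gamma$ be a countable subgroup of $\Homeo_+(S^1)$.

1) There exists an infinite simple subgroup $G$ of $\Homeo_+(S^1)$ which contains $\Gamma$ and has Property (T).

2) If $\Gamma\subseteq\Diff^\infty_+(S^1)$ and $0<\alpha<1/2$, then $G$ can be chosen inside $\Diff^{1+\alpha}_+(S^1)$.
\end{thm}

To our knowledge, no infinite Kazhdan subgroup of $\Homeo_+(S^1)$ was previously known. The closest earlier result goes in the opposite direction. Navas \cite{Na1} proved that every Kazhdan subgroup of $\Diff_+^{1+\alpha}(S^1)$ is finite when $\alpha>1/2$, and this remains true for $\alpha=1/2$ by the work of Bader, Furman, Gelander and Monod \cite{BFGM}. Together with Theorem \ref{main}, this determines the critical regularity.

\begin{cor}\label{sharp}
Let $0<\alpha<1$. The following are equivalent.
\begin{itemize}
\item[(i)] $\Diff_+^{1+\alpha}(S^1)$ has an infinite subgroup with Property (T).
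\item[(ii)] $\alpha<1/2$.
\end{itemize}
\end{cor}

A group is {\em left-orderable} if it carries a total order invariant under left translations. The references \cite{BHV,Na2} also raise the question of the existence of a nontrivial left-orderable Kazhdan group. We answer it by lifting our groups to the real line.

\begin{cor}\label{order}
Every countable left-orderable group embeds in a left-orderable group with Property (T).
\end{cor}

\begin{rem}
The classical Kazhdan groups, namely lattices in simple Lie groups of higher rank, behave differently. For the rigidity of their actions on the circle and on the line, see Witte \cite{Wi}, Ghys \cite{Gh1}, Burger and Monod \cite{BM}, and Deroin and Hurtado \cite{DH}.
\end{rem}

The group $G$ is generated by finitely many smooth diffeomorphisms and by the time-one map $f$ of a self-similar flow. This flow contains $n$ small copies of itself, slowed down by a factor $m$, and any subset of these copies can be extracted from it by two commutators. In a Hilbert space, $n$ independent steps add up to a displacement of order $\sqrt n$. Hence, if $m$ is much smaller than $\sqrt n$, the powers of $f$ can only move points very slowly. On the other hand, the flow is of class $C^{1+\alpha}$ as soon as $m$ is much larger than $n^\alpha$. These two requirements are compatible exactly when $\alpha<1/2$.

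The flow also contains a list of products of small copies of finitely many elements, including $f$ itself. The products are chosen along expander graphs, which keeps the list short. Through this list, the estimate on the powers of $f$ extends to long words in the generators, and this produces a fixed point.

\begin{rem}
Several ingredients are borrowed. Storing a sequence in a single group element and recovering it by commutators goes back to B.~H.~Neumann and H.~Neumann \cite{NN}; for transformation groups, see Calegari and Freedman, with Cornulier's appendix \cite{CF}, and Avila \cite{Av}. Lemma \ref{extract} is a variant of the infinite repetition arguments of Mather \cite{Mat} and Tsuboi \cite{Ts}. Replacing independent products by products along an expander comes from derandomization \cite{INW,RV}. Finding a fixed point by averaging over a random walk is in the spirit of Gromov \cite{Gr}. The length function in \ref{reminder} is, up to normalization, that of the $H$-metric of \cite{Co2}.
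\end{rem}

\section{Flows on the interval}

\subsection{Disjoint products}

We identify $S^1$ with $\R/\frac32\Z$, and consider the arcs
$$I=[0,1],\qquad J=[1/16,15/16].$$
A homeomorphism is {\em supported} in a set if it is the identity outside this set. We write $h\cdot x=hxh^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$.

\begin{defn}
A {\em flow} is a homomorphism $\tau\mapsto x^\tau$ from $\R$ to the group of homeomorphisms of $S^1$ supported in $I$. The letter $x$ denotes both the flow and its time-one map. A flow is {\em smooth} if it is generated by a $C^\infty$ vector field.

A {\em contraction} of ratio $\rho$ is an element $h$ of $\Diff_+^\infty(S^1)$ which maps $I$ into $I$ and is affine of slope $\rho$ on $I$. A family $(h_\nu)$ of contractions is {\em disjoint} if the intervals $h_\nu(I)$ are pairwise disjoint.
\end{defn}

Given a disjoint family $(h_\nu)$ and flows $x_\nu$, let $\prod_\nu h_\nu\cdot x_\nu^\tau$ be the map which equals $h_\nu\cdot x_\nu^\tau$ on $h_\nu(I)$ and is the identity elsewhere. It is an increasing bijection of $I$, hence a homeomorphism. This defines a flow.

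\begin{lem}\label{selfsim}
Let $(h_\nu)_{\nu\in P\sqcup Q}$ be a disjoint family of contractions. Let $s_\nu$ ($\nu\in P$) be flows, and let $\lambda_\nu$ ($\nu\in Q$) be real numbers. Then there exists a flow $f$ such that
$$f^\tau=\prod_{\nu\in P}h_\nu\cdot s_\nu^\tau\;\prod_{\nu\in Q}h_\nu\cdot f^{\lambda_\nu\tau}\qquad(\tau\in\R).$$
\end{lem}
\bpr The contractions $h_{\nu_1}\cdots h_{\nu_k}h_\nu$, where $k\ge0$, $\nu_1,\dots,\nu_k\in Q$ and $\nu\in P$, form a disjoint family. Take for $f^\tau$ the product of all the maps $(h_{\nu_1}\cdots h_{\nu_k}h_\nu)\cdot s_\nu^{\lambda_{\nu_1}\cdots\lambda_{\nu_k}\tau}$.\epr

\subsection{Extraction by commutators}

Fix three contractions $a_0,a,a_1$, given on $I$ by
$$a_0(p)=\frac{4p+1}{16},\qquad a(p)=\frac{4p+6}{16},\qquad a_1(p)=\frac{4p+11}{16}.$$
They form a disjoint family, and they map $I$ into $J$. For $i=0,1$, fix a smooth diffeomorphism $c_i$, supported in $J$, which coincides with $aa_ia^{-1}$ on $a(I)$.

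Let $W$ be the set of finite words in the two letters $a_0,a_1$, including the empty word, and let $\ell(w)$ be the length of $w\in W$. The family $(wa)_{w\in W}$ is disjoint. To a flow $x$ we associate the flow
$$T(x)^\tau=\prod_{w\in W}(awa)\cdot x^{2^{-\ell(w)-1}\tau}.$$

\begin{lem}\label{extract}
Let $(h_\nu)$ be a disjoint family of contractions, and let $g=\prod_\nu h_\nu\cdot T(x_\nu)^{\tau_\nu}$ for some flows $x_\nu$ and real numbers $\tau_\nu$. For a finite set $A$ of indices, put $c_i^A=\prod_{\nu\in A}h_\nu\cdot c_i$. Then
$$[g,c_0^A]\,[g,c_1^A]=\prod_{\nu\in A}(h_\nu a^2)\cdot x_\nu^{\tau_\nu}.$$
\end{lem}
\bpr All the maps involved preserve each $h_\nu(I)$, and $c_i^A$ is the identity outside the intervals $h_\nu(I)$ with $\nu\in A$. It is therefore enough to show that $t=T(x)^\tau$ satisfies
$$t\,(c_0\cdot t)^{-1}\,t\,(c_1\cdot t)^{-1}=a^2\cdot x^\tau.$$
Since $c_iawa=aa_iwa$ on $I$, we have
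$$c_i\cdot t=\prod_{w\in a_iW}(awa)\cdot x^{2^{-\ell(w)}\tau}.$$
Thus each of the four factors acts on $awa(I)$ through the flow $(awa)\cdot x$. The four times add up to $0$ if $w$ is nonempty, and to $\tau$ if $w$ is empty.\epr

\subsection{The flow $f$}\label{theflow}

We use the expander graphs of Margulis \cite{Mar}, with the estimate of Gabber and Galil (see \cite[Theorem 8.2]{HLW}): {\em for every $N\ge1$, there is an $8$-regular graph on $N^2$ vertices, possibly with loops and multiple edges, whose adjacency operator has norm at most $5\sqrt2$ on the functions of mean zero}. These graphs originate in the relative Property (T) of $\SL_2(\R)\ltimes\R^2$, the smallest of the obstructions to the Haagerup Property listed in \cite[Theorem 1.10]{Co1}.

Put $d=8^{12}$, and define $\eta>0$ by $d^{2\eta}=(3/2)^{1/8}$. Fix $0<\alpha<1/2$. For an integer $r\geq 1$, put
$$n=r^2,\qquad m=\lceil 16(8n)^\alpha\rceil .$$
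As $\alpha<1/2$, the quotient $r/m$ tends to infinity with $r$. We fix $r$ such that
\begin{equation}\label{gain}(r/m)^\eta\ge16.\end{equation}

Choose a disjoint family $b_1,\dots,b_n$ of contractions of ratio $1/(8n)$, with $b_i(I)\subseteq a(I)$. Enumerate $W$ as $w_1,w_2,\dots$ by nondecreasing length, so that $2^{\ell(w_j)}\le j$, and put
$$e_j=a_0w_ja,\qquad e_j'=a_1w_ja.$$
The $b_i$, the $e_j$ and the $e'_j$ together form a disjoint family, and they map $I$ into $J$.

The flow $f$ depends on two data, to be specified in \ref{thegroup}:
\begin{itemize}
\item a finite set $S_0$ of flows, containing the trivial flow;
\item a sequence of flows $(x'_j)_{j\ge1}$.
\end{itemize}
Put $S=S_0\sqcup\{f\}$, where $f$ is, for the moment, an unknown flow.

We define finite sets $\Omega_k$, and flows $x_\omega$ for $\omega\in\Omega_k$, by induction on $k$. Let $\Omega_0$ be a set whose cardinality $M$ is a square, together with a surjection $\omega\mapsto x_\omega$ onto $S$. Suppose that $\Omega_k$ has been defined and has $Md^k$ elements. This number is a square, so $\Omega_k$ is the vertex set of one of the above graphs. Let $\Omega_{k+1}$ be the set of walks of length $12$ in this graph. If $\omega\in\Omega_{k+1}$ goes from $\omega^-$ to $\omega^+$, put
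\begin{equation}\label{pattern}x_\omega^\tau=(a_0\cdot x_{\omega^-}^{-\tau})\,(a_1\cdot x_{\omega^+}^{\tau}).\end{equation}
For $\omega\in\Omega_k$, the flow $x_\omega$ thus has the form
\begin{equation}\label{expand}x_\omega^\tau=\prod_{\ell(w)=k}w\cdot s_w^{\pm\tau},\qquad s_w\in S.\end{equation}
List the flows $x_\omega$, for $\omega\in\Omega_0\sqcup\Omega_1\sqcup\cdots$, as $x_1,x_2,\dots$ by nondecreasing $k$. The index $j$ of an element of $\Omega_k$ satisfies
\begin{equation}\label{index}2^k\le j\le 2Md^k.\end{equation}

\begin{prop}\label{exists}
Put $q_j=128j^2$, and let $(q'_j)$ be any sequence of positive integers. There exists a flow $f$, supported in $J$, such that
\begin{equation}\label{eqf}
f^\tau=\prod_{i=1}^n b_i\cdot T(f)^{\tau/m}\;\prod_{j\ge1}e_j\cdot T(x_j)^{\tau/q_j}\;\prod_{j\ge1}e'_j\cdot T(x'_j)^{\tau/q'_j}.
\end{equation}
\end{prop}
\bpr Expand the right-hand side using the definition of $T$ and (\ref{expand}). The result is an equation of the type solved in Lemma \ref{selfsim}.\epr

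We apply Lemma \ref{extract} to powers of $f$. For $A\subseteq\{1,\dots,n\}$, write $c_0^A=\prod_{i\in A}b_i\cdot c_0$ and $c_1^A=\prod_{i\in A}b_i\cdot c_1$. For all $q\in\Z$ and $j\ge1$, we obtain
\begin{align}
[f^{mq},c_0^A]\,[f^{mq},c_1^A]&=\prod_{i\in A}(b_ia^2)\cdot f^q,\label{rel1}\\
[f^{q_j},e_j\cdot c_0]\,[f^{q_j},e_j\cdot c_1]&=(e_ja^2)\cdot x_j,\label{rel2}\\
[f^{q'_j},e'_j\cdot c_0]\,[f^{q'_j},e'_j\cdot c_1]&=(e'_ja^2)\cdot x'_j.\label{rel3}
\end{align}

\section{Corresponding results for vector fields}

\subsection{Disjoint sums}

Let $B$ be the Banach space of $C^1$ functions $X:\R\to\R$ which vanish outside $I$ and satisfy
$$\|X\|=\sup_{p\ne p'}\frac{|X'(p)-X'(p')|}{|p-p'|^\alpha}<\infty.$$
Viewed as a vector field, an element $X$ of $B$ generates a flow $x$. Each $x^\tau$ belongs to $\Diff_+^{1+\alpha}(S^1)$, because $\log (x^\tau)'(p)=\int_0^\tau X'(x^\sigma(p))\,d\sigma$.

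Let $h$ be a contraction of ratio $\rho$. The flow $h\cdot x$ is generated by the field $h_*X$ which equals $\rho\,X\circ h^{-1}$ on $h(I)$ and vanishes elsewhere. We have $\|h_*X\|=\rho^{-\alpha}\|X\|$.

\begin{lem}\label{sum}
Let $(h_\nu)$ be a disjoint family of contractions, of ratios $\rho_\nu$. Let $X_\nu\in B$ generate the flow $x_\nu$, and suppose that $C=\sup_\nu\rho_\nu^{-\alpha}\|X_\nu\|$ is finite. Then $X=\sum_\nu h_{\nu*}X_\nu$ belongs to $B$, satisfies $\|X\|\le2C$, and generates the flow $\prod_\nu h_\nu\cdot x_\nu$.
\end{lem}
\bpr The derivative of $h_{\nu*}X_\nu$ vanishes outside the interior of $h_\nu(I)$, and is bounded by $C\rho_\nu^\alpha$. Since $\sum\rho_\nu\le1$, the sum converges in the $C^1$ topology.

For any two points $p,p'$, at most two terms contribute to $X'(p)-X'(p')$, and each of them contributes at most $C|p-p'|^\alpha$. This gives the estimate. The last assertion follows from the uniqueness of integral curves.\epr

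In particular, if $X\in B$ generates $x$, then $T(x)$ is generated by a field $TX$ which depends linearly on $X$. Since $4^\alpha\le2$, we have
\begin{equation}\label{normT}\|TX\|\le2\sup_{k\ge0}4^{\alpha(k+2)}2^{-k-1}\|X\|\le4\|X\|.\end{equation}

\subsection{Regularity of the flow $f$}

\begin{prop}\label{regular}
Suppose that the flows in $S_0$ and the flows $x'_j$ are smooth. Then, for a suitable choice of the integers $q'_j$, Equation (\ref{eqf}) has a solution with values in $\Diff_+^{1+\alpha}(S^1)$.
\end{prop}
\bpr We look for a field $F\in B$ generating $f$. Suppose that $x_j$ comes from $\Omega_k$. By (\ref{expand}) and Lemma \ref{sum}, it is then generated by $X_j+\Lambda_jF$, where $X_j\in B$ does not depend on $F$ and $\Lambda_j$ is a linear operator on $B$. By (\ref{index}), we have $2\cdot4^{\alpha k}\le2j$. Hence
$$\|\Lambda_j\|\le2j,\qquad\|X_j\|\le2jC_0,$$
where $C_0$ is the largest norm of a field generating a flow in $S_0$.

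Let $Y_j$ be the field generating $x'_j$, and choose $q'_j\ge\|e'_{j*}TY_j\|$. Equation (\ref{eqf}) holds as soon as $F=F_0+\Lambda F$, where
\begin{align*}
F_0&=\sum_{j\ge1}\frac1{q_j}\,e_{j*}TX_j+\sum_{j\ge1}\frac1{q'_j}\,e'_{j*}TY_j,\\
\Lambda F&=\sum_{i=1}^n\frac1m\,b_{i*}TF+\sum_{j\ge1}\frac1{q_j}\,e_{j*}T\Lambda_jF.
\end{align*}
The ratio $\rho$ of $e_j$ is at least $(4j)^{-2}$, so that $\rho^{-\alpha}\le4j$. By Lemma \ref{sum} and (\ref{normT}), we get $F_0\in B$ and
$$\|\Lambda\|\le2\max\left(\frac{4(8n)^\alpha}{m},\ \sup_{j}\frac{4j\cdot4\cdot2j}{128j^2}\right)\le\frac12.$$
We can therefore take $F=(1-\Lambda)^{-1}F_0$.\epr

\section{Application to Kazhdan's Property}

\subsection{Reminder}\label{reminder}

We defined Property (T) by fixed points. For countable groups, this agrees with Kazhdan's definition, by the Delorme--Guichardet Theorem \cite[Theorem 2.12.4]{BHV}.

Let $G$ be a group with a finite generating set $\Sigma$. Given an isometric action of $G$ on a Hilbert space and a point $v$, put $\delta(v)=\max_{g\in\Sigma}\|gv-v\|$. For $g\in G$, define
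$$|g|=\sup\|gv-v\|,$$
where the supremum runs over all such actions and all points $v$ with $\delta(v)\le1$. This is at most the word length of $g$. We have $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$. By rescaling, $\|gv-v\|\le|g|\,\delta(v)$ for every action and every point $v$.

Let $\varphi$ be a random point of a Hilbert space, taking finitely many values. Its variance is
$$\Var(\varphi)=\E\|\varphi-\E\varphi\|^2=\min_u\E\|\varphi-u\|^2.$$
If $\varphi$ takes each of the values $p,p'$ with probability at least $1/N$, then
\begin{equation}\label{twovalues}\|p-p'\|^2\le2N\,\Var(\varphi).\end{equation}
Isometries are affine, so they commute with $\E$ and preserve variances.

\begin{lem}\label{cube}
Let $F_1,\dots,F_R$ be sets of isometries of a Hilbert space, each containing the identity and having at most $N$ elements. Let $v$ be a point such that $\|g_1\cdots g_Rv-v\|\le D$ for all choices of $g_i\in F_i$. Then there exist an index $i$ and a point $z$ such that
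$$\|z-v\|\le D\qquad\text{and}\qquad\|gz-z\|\le D\sqrt{2N/R}\quad\text{for all }g\in F_i.$$
\end{lem}
\bpr Choose the $g_i\in F_i$ uniformly and independently, and put $z_i=\E(g_{i+1}\cdots g_Rv)$. Since the sets contain the identity, $\|z_i-v\|\le D$. Conditioning on $g_i$ gives
$$\Var(g_i\cdots g_Rv)=\Var(g_{i+1}\cdots g_Rv)+\Var(g_iz_i).$$
Hence $\sum_i\Var(g_iz_i)=\Var(g_1\cdots g_Rv)\le D^2$. One of the terms is at most $D^2/R$, and (\ref{twovalues}) concludes.\epr

\begin{lem}\label{mixing}
Let $\varphi,\psi$ be maps from $\Omega_k$ to a Hilbert space. For the uniform probabilities on $\Omega_k$ and $\Omega_{k+1}$, we have
$$\E_{\omega\in\Omega_{k+1}}\|\varphi(\omega^-)-\psi(\omega^+)\|^2\ge\frac34\big(\Var(\varphi)+\Var(\psi)\big).$$
\end{lem}
\bpr Both $\omega^-$ and $\omega^+$ are uniformly distributed. Subtracting their means from $\varphi$ and $\psi$ does not increase the left-hand side, so we may assume that these means vanish. Taking coordinates, we may also assume that $\varphi,\psi$ are real-valued. Since $(5\sqrt2/8)^{12}<1/4$, the spectral estimate quoted in \ref{theflow} gives
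$$2\,\E\big(\varphi(\omega^-)\psi(\omega^+)\big)\le\frac12\sqrt{\Var(\varphi)\Var(\psi)}\le\frac14\big(\Var(\varphi)+\Var(\psi)\big).$$
It remains to expand the square.\epr

\subsection{The group $G$}\label{thegroup}

We treat both parts of Theorem \ref{main} together. In Case 1), put $\GG=\Homeo_+(S^1)$ and take $\alpha=1/4$ in \ref{theflow}. In Case 2), put $\GG=\Diff^\infty_+(S^1)$.

Let $K=[15/16,25/16]$ be the closure of $S^1\smallsetminus J$, and let $\varrho$ be the rotation $p\mapsto p+1/\sqrt2$. It has infinite order, and it maps $K$ into $(0,1)$. Let $\GG_0$ be the group of elements of $\GG$ supported in a compact subset of $(0,1)$.

\begin{lem}\label{fragment}
1) The group $\GG$ is generated by the elements $g$ such that $g(J)\subseteq J$.

2) Each such $g$ can be written $y_gz_g$, where $y_g\in\GG_0$ coincides with $g$ on $J$, and $z_g\in\GG$ is supported in $K$. In particular, $\varrho\cdot z_g\in\GG_0$.

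3) Every element of $\GG_0$ is a finite product of time-one maps of flows. If the element is smooth, the flows can be chosen smooth.
\end{lem}
\bpr 1) For its usual topology, $\GG$ is a connected group, and this subset has nonempty interior.

2) Extend the embedding $g|_J:J\to(0,1)$ to an element $y_g$ of $\GG_0$.

3) An increasing homeomorphism of $I$ is conjugate to a translation of $\R$ on each component of the complement of its fixed set. So it is itself the time-one map of a flow. In the smooth case, we use the simplicity of the group of compactly supported $C^\infty$ diffeomorphisms of an open interval (\cite{Th}; see \cite[Chap. 2]{Ba}). The time-one maps of compactly supported smooth vector fields generate a nontrivial normal subgroup of this group, hence all of it.\epr

By the smooth case of Lemma \ref{fragment}, there is a finite set $\Sigma_0$ of smooth diffeomorphisms mapping $J$ into $J$, such that the group generated by $\Sigma_0$ contains
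$$a_0,\ a,\ a_1,\ c_0,\ c_1,\ \varrho.$$
For $g\in\Sigma_0$, write $g=y_gz_g$ as in the lemma, with smooth factors. Since $y_g(J)\subseteq J$, we have $y_g^{-1}(K)\subseteq K$. So there is a smooth diffeomorphism $u_g$ which coincides with $y_g^{-1}$ on $K$, and such that $\varrho\cdot u_g\in\GG_0$.

Using Lemma \ref{fragment} again, we now choose the data of \ref{theflow}.
\begin{itemize}
\item $S_0$ is a finite set of smooth flows, containing the trivial one. Its time-one maps generate a group containing $y_g$, $\varrho\cdot z_g$ and $\varrho\cdot u_g$, for all $g\in\Sigma_0$.
\item $(x'_j)$ is a sequence of flows, smooth in Case 2). Every element of the countable set $\Gamma\cup\Sigma_0\cup\{b_1,\dots,b_n\}$ lies in the group generated by the maps $x'_j$ and $\varrho^{-1}\cdot x'_j$.
\end{itemize}
Let $f$ be given by Proposition \ref{exists} in Case 1), and by Proposition \ref{regular} in Case 2).

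\begin{defn}
Let $G$ be the subgroup of $\Homeo_+(S^1)$ generated by the finite set $\Sigma=\Sigma_0\cup\{f\}$.
\end{defn}

The group $G$ is infinite, since it contains $\varrho$. In Case 2), it lies in $\Diff_+^{1+\alpha}(S^1)$. By (\ref{rel2}) and (\ref{rel3}), it contains all the maps $x_j$ and $x'_j$. Therefore it contains $\Gamma$, the $b_i$, the elements $c_0^A$ and $c_1^A$, and the time-one maps of the flows in $S$.

\subsection{Estimates on displacements}

From now on, $|\cdot|$ is the length function of \ref{reminder} for the pair $(G,\Sigma)$. Constants may depend on all the choices made so far, but never on an action of $G$.

\begin{lem}\label{powers}
We have $|f^q|=O(q^\eta)$ as $q\to+\infty$.
\end{lem}
\bpr Let $q\ge0$ be an integer, and put $h_i=b_ia^2$. By (\ref{rel1}), there is a constant $C_1$, independent of $q$, such that
$$\Big|\prod_{i\in A}h_i\cdot f^q\Big|\le D:=4|f^{mq}|+C_1\qquad\text{for all }A\subseteq\{1,\dots,n\}.$$
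Consider an action and a point $v$ with $\delta(v)\le1$. Apply Lemma \ref{cube} to the $n=r^2$ sets $\{1,h_i\cdot f^q\}$. We get an index $i$ and a point $z$ with $\|z-v\|\le D$, which $h_i\cdot f^q$ moves by at most $2D/r$.

The point $h_i^{-1}z$ lies within $D+|h_i|$ of $v$, and $f^{rq}$ moves it by at most $2D$. So $\|f^{rq}v-v\|\le4D+2|h_i|$. Taking the supremum over actions and points, we obtain
$$|f^{rq}|\le16\,|f^{mq}|+C_2,$$
with $C_2$ independent of $q$.

For real $t\ge0$, let $\beta(t)$ be the maximum of $|f^q|$ over the integers $0\le q\le t$. Euclidean division by $r$ gives
$$\beta(t)\le16\,\beta(tm/r)+C_2+r.$$
Given $t\ge1$, let $k\ge0$ be the integer such that $(r/m)^k\le t<(r/m)^{k+1}$. Since $\beta$ vanishes on $[0,1)$, iterating $k+1$ times gives $\beta(t)=O(16^k)$. By (\ref{gain}), $16^k\le(r/m)^{\eta k}\le t^\eta$.\epr

\begin{lem}\label{local}
Let $g$ be a product of at most $R$ time-one maps of flows in $S$ or their inverses. Then $|g|=O(R^{1/3})$, uniformly in $g$.
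\end{lem}
\bpr The word length of $e_j$ is $O(1+\log j)$. So (\ref{rel2}) and Lemma \ref{powers} give $|x_j|=O(j^{2\eta})$. Let $D_k$ be the maximum of $|x_\omega|$ for $\omega\in\Omega_0\sqcup\dots\sqcup\Omega_k$. By (\ref{index}) and the choice of $\eta$,
\begin{equation}\label{Dk}D_k=O(d^{2\eta k})=O\big((3/2)^{k/8}\big).\end{equation}

Fix $k$, an action, and a point $v_0$ with $\delta(v_0)\le1$. For any point $v$, let $V_l(v)$ be the variance of $x_\omega v$, where $\omega$ is uniformly distributed in $\Omega_l$. Note that the variance of $(a_i\cdot x_\omega)v$ is $V_l(a_i^{-1}v)$.

Let $0\le l<k$, let $v$ be any point, and let $u$ be the mean of $x_\omega v$ over $\Omega_{l+1}$. By (\ref{pattern}) and Lemma \ref{mixing},
$$V_{l+1}(v)=\E\,\|(a_1\cdot x_{\omega^+})v-(a_0\cdot x_{\omega^-})u\|^2\ge\frac34\big(V_l(a_1^{-1}v)+V_l(a_0^{-1}u)\big).$$
Moreover $\|u-v_0\|\le\|v-v_0\|+D_k$, because each $x_\omega v$ satisfies this inequality. Put $C_3=\max(|a_0|,|a_1|)$. One of the two points $a_1^{-1}v$ and $a_0^{-1}u$, call it $v'$, then satisfies
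$$V_l(v')\le\frac23V_{l+1}(v),\qquad\|v'-v_0\|\le\|v-v_0\|+D_k+C_3.$$

We start from $V_k(v_0)\le D_k^2$ and apply this step $k$ times. We reach a point $z$ with
$$V_0(z)\le(2/3)^kD_k^2,\qquad\|z-v_0\|\le k(D_k+C_3).$$
As $S$ contains the trivial flow, (\ref{twovalues}) shows that each $s\in S$ moves $z$ by at most $\sqrt{2M}\,(2/3)^{k/2}D_k$. Now $\|gv_0-v_0\|\le2\|z-v_0\|+\|gz-z\|$, so
$$|g|\le2k(D_k+C_3)+R\sqrt{2M}\,(2/3)^{k/2}D_k.$$
Take the least $k$ such that $(3/2)^{k/2}\ge R$. By (\ref{Dk}), the right-hand side is $O(R^{1/4}\log R)$.\epr

\begin{lem}\label{positive}
Let $w$ be a product of $R$ elements of $\Sigma$, without inverses. Then $|w|=O(R^{1/3})$, uniformly in $w$.
\end{lem}
\bpr Put $y_f=f$ and $z_f=u_f=1$, and recall that $f$ is supported in $J$. For every $g\in\Sigma$, we now have $g=y_gz_g$, the map $z_g$ is supported in $K$, and $u_g$ coincides with $y_g^{-1}$ on $K$. If $z$ is supported in $K$, then $y_g^{-1}zy_g=u_gzu_g^{-1}$, and this map is again supported in $K$. Hence, for any $y$,
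$$(yz)\,g=(yy_g)\,(u_gzu_g^{-1}z_g).$$
By induction, $w=yz$, where $y$ is a product of $R$ elements $y_g$, and $z$ is a product of at most $3R$ elements $u_g^{\pm1}$ or $z_g$. By the choice of $S_0$, both $y$ and $\varrho\cdot z$ are words of length $O(R)$ in $S$. Since $|w|\le|y|+|\varrho\cdot z|+2|\varrho|$, Lemma \ref{local} applies.\epr

\subsection{Property (T) and simplicity}~

\medskip

\noindent\textbf{Proof of Theorem \ref{main}.} In view of \ref{thegroup}, it remains to show that $G$ has Property (T) and is simple.

Let $G$ act isometrically on a Hilbert space, and let $N$ be the cardinality of $\Sigma\cup\{1\}$. By Lemma \ref{positive}, there is a constant $C$ such that every product of $R$ elements of $\Sigma\cup\{1\}$ moves any point $v$ by at most $CR^{1/3}\delta(v)$. Lemma \ref{cube} provides a point $v'$ with
$$\|v'-v\|\le CR^{1/3}\delta(v),\qquad\delta(v')\le C\sqrt{2N}\,R^{-1/6}\delta(v).$$
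Fix $R$ such that $C\sqrt{2N}\,R^{-1/6}\le1/2$. Repeating the step $v\mapsto v'$ gives a Cauchy sequence along which $\delta$ tends to $0$. Its limit is fixed by $G$. Thus $G$ has Property (T).

Let $H$ be a nontrivial normal subgroup of $G$. A nontrivial element of $H$ sends some open arc $U$ off itself. For suitable integers $k,l$, the element $\varrho^ka^l$ maps $I$ into $U$. After conjugating, we find $h\in H$ with $h(I)\cap I=\emptyset$.

If $x,y\in G$ are supported in $I$, then $h\cdot x^{-1}$ commutes with both of them, so that $[x,y]=[[x,h],y]\in H$. By (\ref{rel2}) and (\ref{rel3}), $H$ therefore contains all the $x_j$ and all the $x'_j$. Now $f$ is one of the $x_j$, and $\Sigma_0$ lies in the normal closure of the $x'_j$. Hence $H=G$.\epr

\subsection{Groups acting on the line}~

\medskip

\noindent\textbf{Proof of Corollary \ref{order}.} A countable group is left-orderable if and only if it embeds in $\Homeo_+(\R)$ \cite[Theorem 6.8]{Gh2}. So we may view the given group $\Gamma$ as a subgroup of $\Homeo_+(S^1)$ fixing a point. By Theorem \ref{main}, some infinite simple Kazhdan subgroup $G$ of $\Homeo_+(S^1)$ contains both $\Gamma$ and the rotation of order two.

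Let $\widetilde G\subseteq\Homeo_+(\R)$ be the group of all lifts of elements of $G$. It is left-orderable. It contains a copy of $\Gamma$, namely the lifts fixing a chosen preimage of the fixed point. It is a central extension of $G$ by the infinite cyclic group generated by a deck transformation $\zeta$.

Since $G$ is perfect, the abelianization of $\widetilde G$ is generated by the image of $\zeta$. But $\zeta$ is the square of a lift of the rotation of order two, so this cyclic group cannot be infinite. By a theorem of Serre \cite[Theorem 1.7.11]{BHV}, a central extension of a Kazhdan group has Property (T) whenever its abelianization is finite. So $\widetilde G$ has Property (T).\epr

\begin{rem}
The groups in Theorem \ref{main} and Corollary \ref{order} are finitely generated. We do not know whether an infinite finitely presented Kazhdan group can act faithfully on the circle.
\end{rem}

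\end{document}
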